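\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\de}{\mathrel{\mathop:}=}
\newcommand{\ie}{\mathrm{i}}
\newcommand{\dif}[1]{\,\mathrm{d}#1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}

\title[Gaps between zeroes of $L$-functions of every degree]{Unconditional results on gaps between zeroes of $L$-functions of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L(s)$ be the $L$-function of a cuspidal automorphic representation of $\mathrm{GL}(d)$ over $\mathbb{Q}$, or the Dedekind zeta-function of a field of degree $d$. We prove that a positive proportion of the gaps between consecutive ordinates of its zeroes are at most $4d/(4d+3)$ times the average spacing. For the Riemann zeta-function the constant is $4/7$. We deduce Selberg's inequalities $\mu_0<1<\lambda_0$ in every degree, and obtain corresponding results in every interval $[T,T+T^a]$ with $0<a\le1$. The proof needs no Riemann Hypothesis, no Ramanujan conjecture, and no zero-density estimate.
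\end{abstract}

\maketitle

\section{Introduction}

Let $L(s)$ be an $L$-function of degree $d$, with nontrivial zeroes $\rho=\beta+\ie\gamma$. List the positive ordinates, with multiplicity, as $\gamma_1\le\gamma_2\le\cdots$, and let $N(T)$ count those up to $T$. The average size of $\gamma_{n+1}-\gamma_n$ is $2\pi/(d\log\gamma_n)$, and we put
\[
\mu_0\de\liminf_{n\to\infty}\frac{\gamma_{n+1}-\gamma_n}{2\pi/(d\log\gamma_n)},\qquad
\lambda_0\de\limsup_{n\to\infty}\frac{\gamma_{n+1}-\gamma_n}{2\pi/(d\log\gamma_n)}.
\]
To measure how often small gaps occur, fix $0<a\le1$ and write
\[
H\de T^a,\qquad \theta\de\frac ad,\qquad \Delta\de\frac{2\pi}{d\log(2T)},
\]
\[
D(\mu,T)\de\frac{\left|\{n\colon T<\gamma_n\le T+H,\ \gamma_{n+1}-\gamma_n\le\mu\Delta\}\right|}{N(T+H)-N(T)}.
\]
Random matrix theory predicts that $D(\mu,T)\gg1$ for every $\mu>0$.

For $\zeta(s)$ and $a=1$, Selberg and Fujii \cite{Fujii} found that $D(\mu,T)\gg1$ for some $\mu<1$, and that $\mu_0<1<\lambda_0$; see Heath-Brown's account in \cite[Section 9.26]{Titchmarsh}. Simoni\v{c}, Trudgian and Turnage-Butterbaugh \cite{STT} made the argument explicit, with constants extremely close to $1$, and Zhao \cite{Zhao} improved their values. Much more follows from the Riemann Hypothesis (RH). After the work of Conrey et al.\ \cite{CGGGH} and others, pair correlation gave a positive proportion for $\mu>0.6039$ on RH, and the constant $0.5769$ under further hypotheses; see \cite{BGMM,CGL}. Lamzouri \cite{Lam2} has recently taken up that approach without RH. Bondarenko and Heap \cite{BH} and, independently, Durkan and Pearce-Crump \cite{DPC} proved that $\mu_0\le1/2$. The latter authors also showed, on RH, that $D(\mu,T)\gg1$ for every $\mu>1/2$. In higher degree, Barrett et al.\ \cite{BMM} bounded $\mu_0$ by pair correlation on the Generalised Riemann Hypothesis, obtaining $0.823$ for $d=2$.

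As is noted in \cite{DPC}, RH is easily removed from a bound for $\mu_0$, since a zero off the critical line shares its ordinate with its reflection. This observation does not give a positive proportion: a very sparse set of such zeroes can dominate an explicit formula. The argument of Selberg and Fujii controls them through Selberg's zero-density estimate. No such estimate is known for cuspidal $L$-functions of degree $d\ge3$ in general, or for $\zeta(s)$ when $a$ is small. The purpose of this paper is to dispense with it.

We work with the functions $L(s)$ that satisfy the following three conditions.
\begin{enumerate}
\item[(A)] For $\Re s\ge 3/2$ we have $L(s)=\exp\sum_n b(n)n^{-s}$, where $b(n)$ is supported on prime powers and $b(n)\ll n^{\vartheta}$ for some $\vartheta<1/2$.
\item[(B)] There is a function $G(s)=G_0(s)Q^s\prod_{j=1}^{j_0}\Gamma(\alpha_js+\beta_j)$, with $G_0$ a nonzero polynomial, $Q>0$, $\alpha_j>0$ and $\beta_j\in\mathbb{C}$, such that $\xi\de GL$ is entire of finite order and $\xi(1-\bar s)=\overline{\xi(s)}$. The degree is $d\de2\sum_j\alpha_j\ge1$, and the nontrivial zeroes are those of $\xi$.
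\item[(C)] For some $\kappa\ge1$,
\[
\sum_{p\le x}\frac{|b(p)\log p|^2}{p}\sim\frac\kappa2\log^2x,\qquad
\sum_p\sum_{k\ge2}\frac{|b(p^k)\log p^k|^2}{p^k}<\infty .
\]
\end{enumerate}
These hold for Dedekind zeta-functions, where (C) follows from Chebotarev's theorem. They also hold, with $\kappa=1$, for $L(s,\pi)$ whenever $\pi$ is a unitary cuspidal automorphic representation of $\mathrm{GL}(d)$ over $\mathbb{Q}$. For (A), with $\vartheta=1/2-1/(d^2+1)$, and for (B), see \cite[Section 2 and Appendix]{RS}. Hypothesis~H of Rudnick and Sarnak asserts that the second sum in (C) converges for each fixed $k\ge2$. It was proved for $d\le3$ in \cite{RS} and for all $d$ by Jiang \cite{Jiang}. The large values of $k$ are covered by (A), and the asymptotic formula in (C) then follows from \cite[Proposition 2.3]{RS}.

\begin{theorem}\label{thm:main}
Let $L(s)$ satisfy \textup{(A)--(C)}, and let $0<a\le1$. There are constants $\delta>0$ and $\lambda>1$, depending only on $a/d$ and $\kappa$, such that for all large $T$
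\[
D\left(\frac{4d}{4d+3a},\,T\right)\ge\delta,
\]
and the gaps longer than $\lambda\Delta$ cover a subset of $[T,T+H]$ of measure at least $(\lambda-1)H$. In particular, $\mu_0<1<\lambda_0$.
\end{theorem}

For $a=1$ and $d=1,2,3,4$ the constants are $4/7$, $8/11$, $4/5$ and $16/19$. To our knowledge, neither a positive proportion of small gaps nor the inequality $\lambda_0>1$ was previously known unconditionally for general cuspidal $L$-functions of degree $d\ge3$.

\begin{corollary}\label{cor:zeta}
Unconditionally, a positive proportion of the gaps between consecutive ordinates of the zeroes of $\zeta(s)$ are at most $4/7=0.5714\ldots$ times the average spacing.
\end{corollary}

This is below both of the conditional pair correlation constants quoted above.\footnote{A proof of RH for $\zeta(s)$ would make the result of \cite{DPC} unconditional, and so supersede Corollary \ref{cor:zeta}, though not Theorem \ref{thm:main}. An announcement of such a proof is mentioned in \cite{Pintz}; we have not seen it and make no use of it.} If we ask for fewer gaps, then we reach the analogue of the constant $1/2$ of \cite{BH,DPC}.

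\begin{theorem}\label{thm:power}
Let $L(s)$ satisfy \textup{(A)--(C)}, let $0<a\le1$, and let $d/(d+a)<\mu<1$. For every $\varepsilon>0$ and all large $T$, at least $T^{a-d(1/\mu-1)-\varepsilon}$ indices $n$ satisfy $T<\gamma_n\le T+H$ and $\gamma_{n+1}-\gamma_n\le\mu\Delta$. In particular, $\mu_0\le d/(d+1)$.
\end{theorem}

Our starting point is the idea of Bondarenko and Heap \cite{BH}, which is to integrate a quotient of shifted $L$-functions against a M\"obius resonator. As in \cite{DPC}, we exclude small primes from the resonator. Fix $0<\mu<1$ and put $h\de\mu\Delta$. Given $\varepsilon,\ell\in(0,1)$, a \emph{resonator of type $(\varepsilon,\ell)$} is a Dirichlet polynomial
\[
R(s)=\sum_{n\in\cN}\frac{r(n)}{n^s},\qquad r(n)\de\prod_{p\mid n}\left(-b(p)p^{-\ie h}\right).
\]
Here $\cN=\cN(T)$ is a nonempty set of squarefree integers $n\le H^\ell$, closed under taking divisors, all of whose prime factors exceed $H^{\varepsilon}$. Define
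\[
\Sigma(R)\de\sum_{n\in\cN}\frac{|r(n)|^2}{n}\sin(\pi\mu+h\log n),\qquad
\|R\|_q\de\left(\frac1H\int_T^{T+H}\left|R(\tfrac12+\ie t)\right|^q\dif t\right)^{1/q},
\]
with the usual meaning when $q=\infty$. Theorems \ref{thm:main} and \ref{thm:power} rest on the next two results.

\begin{theorem}\label{thm:criterion}
Let $c_0>0$ and $2<q\le\infty$. If $T$ is large and $R$ is a resonator of type $(\varepsilon,\ell)$ with $\Sigma(R)\le-c_0$, then
\[
\|R\|_q\,D(\mu,T)^{\frac12-\frac1q}\ge c_1,
\]
where $c_1>0$ depends only on $\theta$, $\kappa$, $\varepsilon$, $\ell$ and $c_0$.
\end{theorem}

\begin{theorem}\label{thm:resonator}
\textup{(i)} Let $\mu=4/(4+3\theta)$. There are $\varepsilon,\ell\in(0,1)$, $c_0>0$, $q>2$ and $C>0$, depending only on $\theta$, such that for all large $T$ some resonator of type $(\varepsilon,\ell)$ satisfies $\Sigma(R)\le-c_0$ and $\|R\|_q\le C$.

\textup{(ii)} Let $0<\ell<1$ and $1/(1+\theta\ell)<\mu<1$. There are $\varepsilon\in(0,1)$ and $c_0>0$ such that for all large $T$ some resonator of type $(\varepsilon,\ell)$ satisfies $\Sigma(R)\le-c_0$.
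\end{theorem}

There are two new steps. In Theorem \ref{thm:criterion} we do not estimate the contribution of zeroes off the critical line. We cancel it with a weight whose cost depends only on the number of these zeroes, wherever they lie. The weight comes from counting dimensions, an argument prompted by the linear algebra in the work of Alp\"oge and Furman \cite{AF} and Lamzouri \cite{Lam1} on simple critical zeroes.

To use this weight we need a bounded moment of $R$ beyond the second. The fourth moment would confine us to $n\le H^{1/2}$. In Theorem \ref{thm:resonator} we reach almost to $H$ by restricting $n$ to a class of integers introduced by Schinzel and Szekeres \cite{SS}.

In Section \ref{sec:deduction} we deduce Theorems \ref{thm:main} and \ref{thm:power} and discuss what the method leaves open. Theorem \ref{thm:criterion} is proved in Section \ref{sec:criterion}, and Theorem \ref{thm:resonator} in Section \ref{sec:resonator}.

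\section{Proof of Theorems \ref{thm:main} and \ref{thm:power}}\label{sec:deduction}

In this section we take Theorems \ref{thm:criterion} and \ref{thm:resonator} for granted. The Riemann--von Mangoldt formula, which follows from (A) and (B) in the usual way, gives
\begin{equation}\label{eq:count}
N\de N(T+H)-N(T)=\frac{d}{2\pi}H\log T+O(H)\sim\frac H\Delta .
\end{equation}

\begin{remark}
Throughout, $T$ is large in terms of $L(s)$ and of all fixed parameters. Implied constants may depend on these unless a subscript indicates otherwise. Note that $0<\theta\le1$.
\end{remark}

\subsection{Proof of the small gaps result}
Let $\mu=4/(4+3\theta)=4d/(4d+3a)$. Inserting the resonator from Theorem \ref{thm:resonator}(i) into Theorem \ref{thm:criterion} gives
\[
D(\mu,T)\ge\delta\de(c_1/C)^{2q/(q-2)}.
\]

\subsection{Proof of the large gaps result}
Keep these values of $\mu$ and $\delta$, and set $\lambda\de1+(1-\mu)\delta/2$. The interval $[T,T+H]$ is covered by the $N$ gaps that begin in $(T,T+H]$, together with the preceding gap. At least $\delta N$ of them have length at most $\mu\Delta$. If the gaps longer than $\lambda\Delta$ cover a part of $[T,T+H]$ of measure $M$, then
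\[
H\le M+\lambda\Delta(N+1)-(\lambda-\mu)\Delta\delta N .
\]
By \eqref{eq:count} we have $M/H\ge1-\lambda+(\lambda-\mu)\delta+o(1)$. Since $(\lambda-\mu)\delta>2(\lambda-1)$, it follows that $M\ge(\lambda-1)H$. Hence $\lambda_0\ge\lambda$, and Theorem \ref{thm:main} is proved.

\subsection{Proof of Theorem \ref{thm:power}}
The hypothesis on $\mu$ says that $\ell_0\de(1/\mu-1)/\theta$ lies in $(0,1)$. For $\ell_0<\ell<1$, take the resonator from Theorem \ref{thm:resonator}(ii). Cauchy's inequality and Lemma \ref{lem:coeff} below give $\|R\|_\infty^2\ll H^\ell$. By Theorem \ref{thm:criterion} with $q=\infty$, the number of gaps in question is $\gg NH^{-\ell}\gg H^{1-\ell}$. As $H^{1-\ell_0}=T^{a-d(1/\mu-1)}$, it remains to take $\ell$ close to $\ell_0$.

\subsection{Limitations of the method}
If the resonator in Theorem \ref{thm:resonator}(ii) satisfied $\|R\|_q\ll1$ for some $q>2$, we should obtain a positive proportion for every $\mu>d/(d+a)$. We cannot prove such a bound, and so Corollary \ref{cor:zeta} stops short of the value $1/2$ known on RH. The model of the Alternative Hypothesis in \cite{LR} suggests that passing $1/2$ requires information of a different kind.

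As in \cite{STT,DPC}, gaps of length zero are counted, and we do not claim that the small gaps separate distinct ordinates. Also, our large gaps occupy a positive proportion of the interval, but we do not show that they are a positive proportion in number. For $\zeta(s)$ and $a=1$ that step uses the mean square of the gaps (see \cite{STT}), for which we have no substitute in general.

\section{Cancelling crowded zeroes and the proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

Write $s=\sigma+\ie t$ and $f^*(s)\de\overline{f(1-\bar s)}$. Thus $\xi^*=\xi$, and $ff^*=|f|^2$ on the critical line.

\subsection{Preliminary results}
We begin with the weight.

\begin{lemma}\label{lem:weight}
Let $J\ge1$ be an integer and let $\mathcal{Z}$ be a finite multiset of complex numbers. There is an entire function $K=K^*$ which vanishes at every point of $\mathcal{Z}$, to at least its multiplicity, and satisfies
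\[
0\le K(\tfrac12+\ie t)\le1,\qquad |K(s)|\le e^{2\pi J|\sigma-1/2|/H},
\]
\[
\frac1H\int_T^{T+H}\left(1-K(\tfrac12+\ie t)\right)\dif t\le\frac{|\mathcal{Z}|}{J}.
\]
\end{lemma}

\begin{proof}
Let $V$ be the inner product space with orthonormal basis
\[
e_j(s)\de e^{-2\pi j(s-1/2)/H},\qquad 0\le j<J.
\]
The norm of $f\in V$ is then $\|f\|_2$. Vanishing on $\mathcal{Z}$ imposes $|\mathcal{Z}|$ linear conditions, so it defines a subspace of dimension $J'\ge J-|\mathcal{Z}|$. Choose an orthonormal basis $f_1,\dots,f_{J'}$ of this subspace, and put
\[
K\de\frac1J\sum_{i\le J'}f_if_i^*.
\]
Then $K=K^*$ vanishes on $\mathcal{Z}$. On the critical line it is nonnegative, and its mean over $[T,T+H]$ is $J'/J$. Bessel's inequality gives $\sum_i|f_i(s)|^2\le\sum_j|e_j(s)|^2$. The right side is at most $J$ if $\sigma\ge1/2$, and at most $Je^{4\pi J(1/2-\sigma)/H}$ if $\sigma\le1/2$. Using this at $s$ and at $1-\bar s$, we obtain both upper bounds from Cauchy's inequality.
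\end{proof}

The next lemma collects some standard estimates.

\begin{lemma}\label{lem:standard}
Fix $B\ge2$. In the region $|\sigma-1/2|\le B$, $T\le t\le2T$, the function $G_h(s)\de G(s+\ie h)/G(s)$ is holomorphic, and
\[
G_h(s)=e^{\ie\pi\mu}+O(1/\log T).
\]
Every unit interval in $[T,2T]$ contains a number $t$, not the ordinate of a zero, such that $|\xi(s+\ie h)/\xi(s)|\le\exp(O(\log^2T))$ for $|\sigma-1/2|\le B$.
\end{lemma}

\begin{proof}
Stirling's formula gives $(G'/G)(s)=\frac d2\log T+O(1)$, and the first claim follows by integration. By (A), (B) and the Phragm\'en--Lindel\"of principle, $L(s)$ has polynomial growth in vertical strips, while $|L(2+\ie t)|\gg1$. As in \cite[Sections 9.2 and 9.6]{Titchmarsh}, it follows that a unit interval contains $O(\log T)$ ordinates and that
\[
\log|L(s)|=\sum_{|\gamma-t|\le1}\log|s-\rho|+O(\log T).
\]
Now choose $t$ at distance $\gg1/\log T$ from every ordinate.
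\end{proof}

We use the mean value theorem of Montgomery and Vaughan \cite{MV} in the form given in \cite[Lemma 1]{Tsang}. For finite sums and any interval $I$,
\begin{equation}\label{eq:MV}
\int_I\sum_n\frac{u_n}{n^{1/2+\ie t}}\,\overline{\sum_n\frac{v_n}{n^{1/2+\ie t}}}\dif t
=|I|\sum_n\frac{u_n\overline{v_n}}{n}+O\Bigg(\sqrt{\sum_n|u_n|^2\sum_n|v_n|^2}\Bigg),
\end{equation}
with an absolute implied constant. Also, partial summation in (C) shows that, for fixed $0<x<y$,
\begin{equation}\label{eq:primes}
\sum_{H^x<p\le H^y}\frac{|b(p)|^2}{p}=\kappa\log\frac yx+o(1).
\end{equation}

\begin{lemma}\label{lem:coeff}
Let $R$ be a resonator of type $(\varepsilon,\ell)$, and define $v(n)$ by
\[
\frac{L(s+\ie h)}{L(s)}R(s)=\sum_{n\ge1}\frac{v(n)}{n^s}\qquad(\sigma\ge2).
\]
Then $v(n)=r(n)n^{\ie h}$ for $n\in\cN$. Moreover, $\sum_n|v(n)|n^{-2}\ll1$, and
\[
\sum_{n\in\cN}\frac{|r(n)|^2}{n}\ll_{\kappa,\varepsilon}1,\qquad
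\sum_{n\le H}\frac{|v(n)|^2}{n}\ll_{\kappa,\varepsilon}1 .
\]
\end{lemma}

\begin{proof}
Let $g(n)$ be the Dirichlet coefficients of $L(s+\ie h)/L(s)$. They are multiplicative, with $g(p)=b(p)(p^{-\ie h}-1)$. If $n\in\cN$, then every divisor of $n$ lies in $\cN$, so
\[
v(n)=\prod_{p\mid n}\left(g(p)+r(p)\right)=\prod_{p\mid n}(-b(p))=r(n)n^{\ie h}.
\]
By (A) we have $\sum|v(n)|n^{-2}\le\exp(3\sum|b(n)|n^{-2})\ll1$. By \eqref{eq:primes},
\[
\sum_{n\in\cN}\frac{|r(n)|^2}{n}\le\prod_{H^\varepsilon<p\le H}\left(1+\frac{|b(p)|^2}{p}\right)\le\varepsilon^{-\kappa}+o(1).
\]

For $|z|\le1$ we have $\sum_{k\ge0}g(p^k)p^{-k/2}z^k=\exp f_p(z)$, where
\[
f_p(z)\de\sum_{k\ge1}b(p^k)\left(p^{-\ie kh}-1\right)p^{-k/2}z^k .
\]
Since $|p^{-\ie kh}-1|\le h\log p^k$ and $\vartheta<1/2$, we have $f_p(z)\ll h$ uniformly in $p$. Hence $|e^{f_p(z)}-1|\le2|f_p(z)|$. Parseval's identity on $|z|=1$ now gives
\[
\sum_{k\ge1}\frac{|g(p^k)|^2}{p^k}\le4h^2\sum_{k\ge1}\frac{|b(p^k)\log p^k|^2}{p^k}.
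\]
By (C) and the inequality $h\log H\le2\pi$, the sum of the right side over $p\le H$ is $O_\kappa(1)$. Therefore $\sum_{n\le H}|g(n)|^2/n\ll_\kappa1$. Finally, an integer $n\le H$ has at most $2^{1/\varepsilon}$ divisors in $\cN$, whence
\[
|v(n)|^2\le2^{1/\varepsilon}\sum_{m\mid n,\ m\in\cN}|r(m)|^2|g(n/m)|^2 .
\]
Dividing by $n$ and summing completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
Put
\[
\eta\de\frac{1-\ell}{3},\qquad B\de\frac5\eta,\qquad X\de H^{1-\eta}=H^{\ell+2\eta},\qquad J\de\left\lfloor\frac{\eta H\log H}{2\pi}\right\rfloor .
\]
By \eqref{eq:count} we have $J\sim\eta\theta N$. Choose heights $T_1\in[T+1,T+2]$ and $T_2\in[T+H-1,T+H]$ as in Lemma \ref{lem:standard}.

\subsubsection{The weights}
Call the $n$th zero \emph{crowded} if $\gamma_{n+1}-\gamma_n\le h$ or $\gamma_n-\gamma_{n-1}\le h$. A multiple zero is crowded. So is a zero $\rho$ off the critical line, because $1-\bar\rho$ is another zero with the same ordinate.

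Let $\mathcal{Z}$ be the multiset of crowded zeroes with $T_1<\gamma<T_2$. Each of them is an endpoint of a gap counted by $D(\mu,T)$, so $|\mathcal{Z}|\le2D(\mu,T)N$. The function $K$ from Lemma \ref{lem:weight} therefore satisfies
\begin{equation}\label{eq:K}
|K(s)|\le H^{\eta|\sigma-1/2|},\qquad
\frac1H\int_T^{T+H}\left(1-K(\tfrac12+\ie t)\right)\dif t\le\frac{3D(\mu,T)}{\eta\theta}.
\end{equation}
To localise in $t$ we use the entire function
\[
W(s)\de\frac1{\sqrt\pi}\int_{T+H/4}^{T+3H/4}e^{(s-1/2-\ie y)^2}\dif y .
\]
We have $W=W^*$ and $0<W(\frac12+\ie t)\le1$. For $|\sigma-1/2|\le B$ we have $W(s)\ll1$, and $W(s)\ll e^{-H^2/20}$ when $t\in\{T_1,T_2\}$. Together with Lemma \ref{lem:standard}, the last bound shows that all horizontal integrals below are $o(1)$.

\subsubsection{The sum over zeroes}
Let
\[
\Phi(s)\de\frac{\xi(s+\ie h)}{\xi(s)},\qquad \Psi\de RR^*KW,\qquad
\mathcal{I}\de\int_{T_1}^{T_2}(\Phi\Psi)(\tfrac12+B+\ie t)\dif t .
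\]
Then $\Phi^*=\Phi$ and $\Psi^*=\Psi$, and $\Psi\ge0$ on the critical line. Integrate $\Phi\Psi/(2\pi\ie)$ around the rectangle $|\sigma-1/2|\le B$, $T_1\le t\le T_2$. By symmetry the vertical sides contribute
\[
\frac{\mathcal{I}-\overline{\mathcal{I}}}{2\pi}=\frac{\ie}{\pi}\Im\mathcal{I}.
\]

The factor $K$ removes the poles at the crowded zeroes. Every other zero in the rectangle is simple and of the form $\rho=1/2+\ie\gamma$. In terms of the real function $\Xi(t)\de\xi(\frac12+\ie t)$, the residue there is $\ie\Psi(\rho)\Xi(\gamma+h)/\Xi'(\gamma)$. As $\Xi$ has no zero in $(\gamma,\gamma+h]$, the numbers $\Xi(\gamma+h)$ and $\Xi'(\gamma)$ have the same sign. Each residue is thus a nonnegative multiple of $\ie$, and so
\begin{equation}\label{eq:positive}
\Im\mathcal{I}\ge-o(1).
\end{equation}

\subsubsection{Returning to the critical line}
Put $A(s)\de\sum_{n\le X}v(n)n^{-s}$. On the line $\sigma=1/2+B$, Lemmas \ref{lem:standard} and \ref{lem:coeff} give
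\[
\Phi(s)R(s)=G_h(s)A(s)+O\left(X^{3/2-B}\right),\qquad R^*(s)\ll H^{\ell(B+1/2)}.
\]
By \eqref{eq:K}, the error term contributes to $\mathcal{I}$ an amount
\[
\ll H\cdot X^{3/2-B}\cdot H^{\ell(B+1/2)}\cdot H^{\eta B}\le H^{3-\eta B}=H^{-2}.
\]
The remaining integrand $G_hAR^*KW$ is holomorphic, so we may move its integral to $\sigma=1/2$. From now on all functions are evaluated at $1/2+\ie t$.

By \eqref{eq:MV} and Lemma \ref{lem:coeff}, both $\|A\|_2$ and $\|R\|_2$ are $O_{\kappa,\varepsilon}(1)$. Replacing $G_h$ by $e^{\ie\pi\mu}$ therefore costs $O(H/\log T)$, and \eqref{eq:positive} becomes
\begin{equation}\label{eq:withK}
\Im\left\{e^{\ie\pi\mu}\int_{T_1}^{T_2}A\overline{R}KW\dif t\right\}\ge-o(H).
\end{equation}

\subsubsection{Comparison with the mean value}
Without $K$ the integral can be evaluated. By the definition of $W$, \eqref{eq:MV} and Lemma \ref{lem:coeff},
\begin{align*}
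\int_\R A\overline{R}W\dif t&=\frac1{\sqrt\pi}\int_\R e^{-y^2}\int_{T+H/4+y}^{T+3H/4+y}A\overline{R}\dif t\dif y\\
&=\frac H2\sum_{n\in\cN}\frac{|r(n)|^2n^{\ie h}}{n}+O(X).
\end{align*}
The range outside $[T_1,T_2]$ contributes $o(1)$, by the decay of $W$. Hence
\begin{equation}\label{eq:withoutK}
\Im\left\{e^{\ie\pi\mu}\int_{T_1}^{T_2}A\overline{R}W\dif t\right\}=\frac H2\Sigma(R)+o(H)\le-\frac{c_0H}2+o(H).
\end{equation}
Subtract \eqref{eq:withoutK} from \eqref{eq:withK}. Since $W$ and $1-K$ take values in $[0,1]$, H\"older's inequality and \eqref{eq:K} give
\[
\frac{c_0}3\le\frac1H\int_T^{T+H}|AR|(1-K)\dif t\le\|A\|_2\,\|R\|_q\left(\frac{3D(\mu,T)}{\eta\theta}\right)^{\frac12-\frac1q}.
\]
As $\|A\|_2\ll_{\kappa,\varepsilon}1$, this proves Theorem \ref{thm:criterion}.

\section{A moment beyond the second and the proof of Theorem \ref{thm:resonator}}\label{sec:resonator}

For a finite set $S=\{x_1>\cdots>x_r\}$ of positive numbers, define
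\[
\|S\|\de x_1+\cdots+x_r,\qquad F(S)\de\max_{1\le j\le r}\left(x_1+\cdots+x_{j-1}+2x_j\right),
\]
with $\|\emptyset\|=F(\emptyset)=0$. Call $S$ \emph{admissible} if $F(S)\le1$. A subset of an admissible set is admissible, and for nonempty $S$ we have
\begin{equation}\label{eq:F}
\|S\|+\min S\le F(S)\le2\|S\|.
\end{equation}
If $x_j=\log p_j/\log H$, then admissibility says that $p_1\cdots p_{j-1}p_j^2\le H$ for all $j$. This is the condition of Schinzel and Szekeres \cite{SS}; see also Tenenbaum \cite{Ten86}.

\subsection{Preliminary results}
The following lemma explains why the condition is useful here.

\begin{lemma}\label{lem:holder}
Let $P_1,\dots,P_r$ be Dirichlet polynomials, and put $Q_j\de P_1\cdots P_{j-1}P_j^2$. If $\|Q_j\|_2\le C'$ for $1\le j\le r$, where $C'\ge1$, then
\[
\|P_1\cdots P_r\|_q\le C'\qquad\text{for}\qquad 2\le q\le\frac{2^{r+1}}{2^r-1}.
\]
\end{lemma}

\begin{proof}
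The exponent of $P_i$ in $\prod_jQ_j^{2^{j-1}}$ is $2^i+\sum_{i<j\le r}2^{j-1}=2^r$. Let $w_j\de2^{j-1}/(2^r-1)$, so that $\sum_jw_j=1$. For $q=2^{r+1}/(2^r-1)$ we then have
\[
|P_1\cdots P_r|^q=\prod_j|Q_j|^{2w_j}.
\]
By H\"older's inequality the mean of the right side is at most $(C')^2\le(C')^q$. Smaller $q$ follow by monotonicity of the norms.
\end{proof}

We must next show that there are many admissible sets. Define a measure $\nu_\varepsilon$ on the finite subsets of $(\varepsilon,\infty)$ by
\[
\int f\dif\nu_\varepsilon\de f(\emptyset)+\sum_{r\ge1}\frac1{r!}\int_{(\varepsilon,\infty)^r}f(\{x_1,\dots,x_r\})\frac{\mathrm{d}x_1\cdots\mathrm{d}x_r}{x_1\cdots x_r}.
\]
Let $\omega$ be Buchstab's function, so that $\omega(u)=0$ for $u<1$, and
\begin{equation}\label{eq:buchstab}
u\omega(u)=1+\int_0^{u-1}\omega(y)\dif y\qquad(u\ge1).
\end{equation}
It is known that $0\le\omega\le1$ and that $\omega(u)$ tends to a limit $\omega_\infty>0$ as $u\to\infty$; see \cite[Chapter III.6]{TenBook}. Under $\nu_\varepsilon$, the sum $\alpha=\|S\|$ has a unit mass at $0$ and otherwise has density
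\begin{equation}\label{eq:density}
\varepsilon^{-1}\omega(\alpha/\varepsilon).
\end{equation}
To see this, scale to $\varepsilon=1$, multiply the density by $\alpha=x_1+\cdots+x_r$, and use the symmetry in the $x_i$. The resulting equation is \eqref{eq:buchstab}.

The decomposition in the next proof is a continuous form of one used by Weingartner \cite{Wein} to count integers with dense divisors.

\begin{lemma}\label{lem:mass}
Let $z(\varepsilon)\de\varepsilon\,\nu_\varepsilon\{S\colon F(S)\le1\}$. Then
\[
z^*\de\limsup_{\varepsilon\to0}z(\varepsilon)>0.76\,\omega_\infty .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:F} and \eqref{eq:density} we have $z(\varepsilon)\le2$ for $\varepsilon\le1$.

Let $S=\{x_1>\cdots>x_r\}$ satisfy $\|S\|<1$. Let $j$ be the largest index with $x_1+\cdots+x_{j-1}+2x_j>1$, taking $j=0$ if there is none. Put $S_1\de\{x_1,\dots,x_j\}$, $S_2\de S\setminus S_1$ and $y\de1-\|S_1\|$. Then
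\begin{equation}\label{eq:split}
y>0,\qquad\text{every element of $S_1$ exceeds $y$},\qquad F(S_2)\le y .
\end{equation}
Conversely, suppose that $S_1$ and $S_2$ satisfy \eqref{eq:split} with $y=1-\|S_1\|$. Then $\|S_2\|<y$ by \eqref{eq:F}. So the union has sum less than $1$, its largest elements are those of $S_1$, and the construction returns the same pair. The correspondence is therefore a bijection. Under it, $\nu_\varepsilon$ becomes the restriction of $\nu_\varepsilon\times\nu_\varepsilon$ to the pairs \eqref{eq:split}.

The pairs with $S_1=\emptyset$ have measure $z(\varepsilon)/\varepsilon$. If $y\le\varepsilon$, then $S_2=\emptyset$, and such pairs have measure at most $1$ by \eqref{eq:density}. Now let $\varepsilon<y<1$. The sets $S_1$ with sum $1-y$ and all elements above $y$ have density $y^{-1}\omega((1-y)/y)$, by \eqref{eq:density} with $y$ in place of $\varepsilon$. By scaling, the sets $S_2$ with $F(S_2)\le y$ have measure $(y/\varepsilon)z(\varepsilon/y)$.

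On the other hand, \eqref{eq:density} shows that $\varepsilon\,\nu_\varepsilon\{\|S\|<1\}\to\omega_\infty$. Thus, as $\varepsilon\to0$,
\[
\omega_\infty+o(1)=z(\varepsilon)+\int_\varepsilon^1z\left(\frac\varepsilon y\right)\omega\left(\frac{1-y}{y}\right)\dif y .
\]
The integrand is bounded, so Fatou's lemma and the substitution $u=(1-y)/y$ yield
\begin{equation}\label{eq:zstar}
\omega_\infty\le z^*\left(1+\int_1^\infty\frac{\omega(u)}{(1+u)^2}\dif u\right).
\end{equation}

On $[1,2]$ we have $\omega(u)=1/u$. On $[2,3]$ we have
\[
u\omega(u)-\frac{4u}7=1+\log(u-1)-\frac{4u}7\le\log\frac74-\frac47<0.
\]
Since $(u\omega(u))'=\omega(u-1)$, induction over unit intervals gives $\omega(u)\le4/7$ for all $u\ge2$. The integral in \eqref{eq:zstar} is therefore at most
\[
\log\frac43-\frac16+\frac4{21}<0.312 .
\]
As $1/1.312>0.76$, the lemma follows.
\end{proof}

This total mass is all the numerical information that we need.

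\begin{lemma}\label{lem:sine}
Let $0<k\le k_0\de8\pi/7$. There is a constant $c(k)>0$ such that
\[
\int_0^1U(\alpha)\sin\left(k\left(\alpha-\tfrac38\right)\right)\dif\alpha\ge c(k)
\]
for every measurable $U\colon[0,1]\to[0,1]$ with $U=1$ on $[0,1/2]$ and $\int_0^1U\ge0.76$.
\end{lemma}

\begin{proof}
Denote the integral by $Y(k)$, and suppose first that $k=k_0$. On $[0,1]$ the function
\[
\psi(\alpha)\de\sin\left(k_0\left(\alpha-\tfrac38\right)\right)=\cos\left(k_0\left(\alpha-\tfrac{13}{16}\right)\right)
\]
decreases as $|\alpha-13/16|$ increases. Let $I$ be the interval $|\alpha-13/16|\le0.12$, and let $\psi_0\de\cos(0.12k_0)>0$. Then $(\mathbf 1_I-(1-U))(\psi-\psi_0)\ge0$ on $[0,1]$. Since $\int_0^1(1-U)\le0.24=|I|$, integration gives $\int_0^1(1-U)\psi\le\int_I\psi$. Hence
\[
k_0Y(k_0)\ge\cos\frac{3\pi}7-\cos\frac{5\pi}7-2\sin(0.12k_0)>0.846-0.836=0.01 .
\]

For general $k$, the hypothesis that $U=1$ on $[0,3/8]$ gives
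\[
Y(k)=\int_0^{5/8}E(y)\sin(ky)\dif y,\qquad E(y)\de U\left(\tfrac38+y\right)-\mathbf 1_{[0,3/8]}(y).
\]
Here $E(y)\le0$ for $y\le3/8$, and $E(y)\ge0$ for $y>3/8$. The ratio $\sin(ky)/\sin(k_0y)$ is positive and nondecreasing on $(0,5/8]$, because $x\cot x$ decreases on $(0,\pi)$ and $5k_0/8<\pi$. Comparing this ratio with its value at $y=3/8$, we find that
\[
Y(k)\ge\frac{\sin(3k/8)}{\sin(3k_0/8)}\,Y(k_0).\qedhere
\]
\end{proof}

\subsection{Construction of the resonator}
Let $\mathcal{S}$ be the family of admissible sets in case (i) of Theorem \ref{thm:resonator}, and the family of sets with $\|S\|\le\ell$ in case (ii). Both families are closed under taking subsets.

Fix $0<\varepsilon<1/2$ and a positive integer $m$. Let $\mathcal{X}$ be the set of numbers $e^{-i/m}$, $i=0,1,2,\dots$, that exceed $\varepsilon$. For $x\in\mathcal{X}$ define
\[
\mathcal{P}_x\de\left\{p\colon xe^{-1/(\kappa m)}<\frac{\log p}{\log H}\le x\right\},\qquad
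P_x(s)\de-\sum_{p\in\mathcal{P}_x}\frac{b(p)}{p^{s+\ie h}}.
\]
The sets $\mathcal{P}_x$ are disjoint because $\kappa\ge1$, and \eqref{eq:primes} gives
\begin{equation}\label{eq:cell}
\sum_{p\in\mathcal{P}_x}\frac{|b(p)|^2}{p}=\frac1m+o(1).
\end{equation}
We take
\begin{equation}\label{eq:R}
R(s)\de\sum_{S\subseteq\mathcal{X},\ S\in\mathcal{S}}\ \prod_{x\in S}P_x(s).
\end{equation}
The corresponding set $\cN$ consists of the products of one prime from each $\mathcal{P}_x$ with $x\in S$, as $S$ varies. It is closed under taking divisors. Hence $R$ is a resonator of type $(\varepsilon/3,\ell)$, where in case (i) we may take $\ell=1-\varepsilon$ by \eqref{eq:F}.

If $n\in\cN$ arises from $S$, then $h\log n=2\pi\mu\theta\|S\|+O(1/m)+o(1)$, with an absolute implied constant. Also $\sum_{S\subseteq\mathcal{X}}m^{-|S|}\le e/\varepsilon$. Writing
\[
\phi(\alpha)\de\sin\left(\pi\mu(1+2\theta\alpha)\right),
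\]
we deduce from \eqref{eq:cell} that, as $T\to\infty$,
\[
\Sigma(R)=\sum_{S\subseteq\mathcal{X},\ S\in\mathcal{S}}m^{-|S|}\phi(\|S\|)+O_\varepsilon(1/m)+o(1).
\]
Only sets with $|S|<1/\varepsilon$ occur. The terms with $|S|=r$ form a Riemann sum of mesh $1/m$ in the variables $\log x_1>\cdots>\log x_r$, over a bounded region whose boundary has measure zero. As $m\to\infty$, the sum therefore tends to
\[
\Sigma_\varepsilon\de\int_{\mathcal{S}}\phi(\|S\|)\dif\nu_\varepsilon(S).
\]
Consequently, if $\Sigma_\varepsilon<0$, then we can fix $m$ so that $\Sigma(R)\le\Sigma_\varepsilon/2$ for all large $T$.

\subsection{Proof of Theorem \ref{thm:resonator}}
We begin with (ii). By \eqref{eq:density} and dominated convergence,
\[
\lim_{\varepsilon\to0}\frac{\varepsilon\Sigma_\varepsilon}{\omega_\infty}=\int_0^\ell\phi(\alpha)\dif\alpha
=\frac{\sin(\pi\mu\theta\ell)\sin\left(\pi\mu(1+\theta\ell)\right)}{\pi\mu\theta}.
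\]
This is negative, since $0<\mu\theta\ell<1<\mu(1+\theta\ell)<2$. Part (ii) follows.

In case (i) we have $\mu(1+3\theta/4)=1$, so that
\[
\phi(\alpha)=-\sin\left(k\left(\alpha-\tfrac38\right)\right),\qquad k\de2\pi\mu\theta=\frac{8\pi\theta}{4+3\theta}\le\frac{8\pi}7 .
\]
Restricting $\nu_\varepsilon$ to admissible sets multiplies the density \eqref{eq:density} by a function $U_\varepsilon(\alpha)$ with values in $[0,1]$. By \eqref{eq:F} we may take $U_\varepsilon=1$ on $[0,1/2]$ and $U_\varepsilon=0$ beyond $1$. Since $\omega(\alpha/\varepsilon)\to\omega_\infty$ in $L^1[0,1]$, we have, as $\varepsilon\to0$,
\[
\frac{z(\varepsilon)}{\omega_\infty}=\int_0^1U_\varepsilon(\alpha)\dif\alpha+o(1),\qquad
\frac{\varepsilon\Sigma_\varepsilon}{\omega_\infty}=\int_0^1U_\varepsilon(\alpha)\phi(\alpha)\dif\alpha+o(1).
\]
By Lemma \ref{lem:mass} there are arbitrarily small $\varepsilon$ for which the first integral is at least $0.76$. For these, the second integral is at most $-c(k)$ by Lemma \ref{lem:sine}. We may thus fix $\varepsilon$ with $\Sigma_\varepsilon<0$, and then fix $m$, both in terms of $\theta$ alone. This gives $\Sigma(R)\le-c_0$ with $c_0\de-\Sigma_\varepsilon/2$.

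It remains to bound $\|R\|_q$. Let $S=\{x_1>\cdots>x_r\}\subseteq\mathcal{X}$ be admissible, and let $1\le j\le r$. The polynomial
\[
P_{x_1}(s)\cdots P_{x_{j-1}}(s)P_{x_j}(s)^2=\sum_n\frac{u_n}{n^s}
\]
is supported on $n\le H^{F(S)}\le H$. Each $n$ arises at most twice when the product is expanded, so \eqref{eq:cell} gives $\sum|u_n|^2/n\le2+o(1)$. By \eqref{eq:MV}, the mean square of this polynomial is bounded by an absolute constant. Lemma \ref{lem:holder} now shows that every term of \eqref{eq:R} has $\|\cdot\|_q$ bounded by an absolute constant, where
\[
q\de\frac{2^{|\mathcal{X}|+1}}{2^{|\mathcal{X}|}-1}>2 .
\]
There are at most $2^{|\mathcal{X}|}$ terms, and $|\mathcal{X}|$ depends only on $\theta$. Minkowski's inequality completes the proof of Theorem \ref{thm:resonator}.

\end{document}
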